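# Burgess' bound for arbitrary boxes and progressions in finite fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a nontrivial multiplicative character of $\mathbb F_q$ has power-saving cancellation on every proper progression of bounded rank and size at least $q^{1/4+\varepsilon}$, apart from an unavoidable subfield term. This settles the Davenport–Lewis problem at the Burgess exponent for boxes of arbitrary shape in $\mathbb F_{p^n}$, for every $n$. We also prove the Paley graph conjecture for sets $A,B\subseteq\mathbb F_p$ of bounded doubling with $|A||B|\ge p^{1/2+\varepsilon}$. The proofs combine the simultaneous shift of Fouvry, Shparlinski and Xi with a new, essentially optimal "few sums, many products" theorem in $\mathbb F_{p^n}$.

## 1. Introduction

Let $q=p^n$, and let $\chi$ be a nontrivial multiplicative character of $\mathbb F_q$, with $\chi(0)=0$. A *progression of rank $d$* is a set
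$$P=\{g_0+m_1g_1+\dots+m_dg_d:\ 0\le m_j<H_j\}\subseteq\mathbb F_q .$$
It is *proper* if $|P|=H_1\cdots H_d$. It is a *box* if moreover $g_1,\dots,g_d$ is a basis over $\mathbb F_p$.

Burgess [Bu] proved power-saving cancellation of $\chi$ on intervals of length $p^{1/4+\varepsilon}$ in $\mathbb F_p$. The problem, going back to Davenport and Lewis [DL], is to reach the same exponent in $\mathbb F_q$, uniformly in the $g_j$.

### 1.1. Previous results

For boxes with $H_1\le\dots\le H_n$, a power saving was known in the following cases, up to subfield obstructions.

| Source | Condition |
|---|---|
| Davenport–Lewis [DL] | $H_1=\dots=H_n\ge p^{n/(2n+2)+\varepsilon}$ |
| Chang [Ch] | $H_1\cdots H_n\ge q^{2/5+\varepsilon}$ |
| Konyagin [Ko] | $H_1\ge p^{1/4+\varepsilon}$ |
| Gabdullin [Ga] | $H_1\cdots H_n\ge q^{1/4+\varepsilon}$ and $n\in\{2,3\}$ |
| Chattopadhyay [Ct] | $H_1^{n-2}H_{n-1}H_n\ge q^{1/4+\varepsilon}$ |

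Alsetri and Shao [AS] reached the exponent $1/4$ for progressions of rank 2 in $\mathbb F_p$, and conjectured it for all ranks.

The main difficulty is to bound the multiplicative energy
$$E(A)=\#\{(a_1,\dots,a_4)\in A^4:a_1a_2=a_3a_4\ne0\}=\sum_{z\ne0}|A^*\cap zA^*|^2,$$
where $A^*=A\setminus\{0\}$ and $zA$ denotes a dilate. For general boxes with sides below about $\sqrt p/2$, Chang proved $E(P)\ll|P|^{11/4}\log p$. The optimal exponent 2 was known for $n\le3$ and for special shapes [Ko, Ga, Ke, Ct].

Recently Lewko [Le] and Miao–Xie [MX] proved a Szemerédi–Trotter theorem in characteristic $p$. By the argument of Elekes and Ruzsa [ER], it gives $E(P)\ll_d|P|^2\log q+|P|^4/p$. This deals with prime fields, and **for $n=1$ we claim only a new proof of Theorems 1 and 3 below**.

For $n\ge2$ this bound is insufficient, because Burgess' method needs $E(P)$ to be much smaller than $|P|^4/\sqrt q$. No incidence bound depending only on $p$ and on cardinalities, such as Yu's sharp refinement [Yu], can supply that. Indeed, for small $\varepsilon$ a progression of size $q^{1/4+\varepsilon}$ fits inside the field with $p^{\lfloor n/2\rfloor}$ elements.

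The Paley graph conjecture predicts a power saving in $\sum_{a\in A,b\in B}\chi(a+b)$ for all $A,B\subseteq\mathbb F_p$ of size at least $p^\varepsilon$. Karatsuba proved it when $|B|\ge p^{1/2+\varepsilon}$ (see [FSX, Appendix A]). For sets of bounded doubling, following Chang [Ch], Volostnov [Vo] proved it when $|A|,|B|\ge p^{1/3+\varepsilon}$. Schoen and Shkredov [SS] obtained cancellation when $|B|\ge p^{1/3+\varepsilon}$ and $|A||B|^2\ge p^{1+\varepsilon}$, and allowed the doubling constants to grow.

### 1.2. New results

**Theorem 1.** *For every $d\ge1$ and $\varepsilon>0$ there are $C,\delta>0$ with the following property. Let $\mathbb F_q$ be any finite field, $\psi$ any additive character, and $P$ a proper progression of rank $d$ with $|P|\ge q^{1/4+\varepsilon}$. Then*
$$\Big|\sum_{x\in P}\chi(x)\psi(x)\Big|\le Cq^{-\delta}|P|+\sum_F\max_{b\ne0}|P\cap bF|,$$
*where $F$ runs over the subfields with $[\mathbb F_q:F]\in\{2,3\}$ such that $\chi$ is trivial on $F^*$.*

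In particular this covers all boxes of volume at least $q^{1/4+\varepsilon}$, for every $n$. The last term is necessary, as $P=F$ shows.

**Theorem 2.** *For all $n,K\ge1$ and $\varepsilon>0$ there are $C,\delta>0$ with the following property. Let $A,B\subseteq\mathbb F_q$, where $q=p^n$, satisfy*
$$|A+A|\le K|A|,\qquad|B+B|\le K|B|,\qquad|A|,|B|\ge q^\varepsilon,\qquad|A||B|\ge q^{1/2+\varepsilon}.$$
*Suppose that $|(A+B)\cap(a+bF)|\le K|F|^{1/2}$ for all $a,b$ and all proper subfields $F$. (This is vacuous if $q=p$.) Then, for all weights with $|\alpha(a)|,|\beta(b)|\le1$,*
$$\Big|\sum_{a\in A}\sum_{b\in B}\alpha(a)\beta(b)\chi(a+b)\Big|\le Cq^{-\delta}|A||B|.$$

This is new already in prime fields, where for sets of equal size it lowers the threshold from $p^{1/3}$ to $p^{1/4}$.

Both theorems rest on an energy estimate. Put
$$M(A)=\max\Big\{1,\ \max_{F,\,a,\,b\ne0}\frac{|A\cap(a+bF)|^2}{|F|}\Big\},$$
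where $F$ runs over all subfields, including $\mathbb F_q$.

**Theorem 3.** *For every $n\ge1$ and $\varepsilon>0$ there are $C,\delta>0$ such that every $A\subseteq\mathbb F_{p^n}$ with $|A+A|\le p^\delta|A|$ satisfies*
$$E(A)\le Cp^\varepsilon M(A)|A|^2 .$$

Thus such a set has $|A|^2p^{-o(1)}$ products as $\delta\to0$, unless it concentrates on an affine copy of a subfield. A box with all sides at most $\sqrt p$ has $M(P)=1$, since an affine subspace of dimension $f$ projects injectively to some $f$ coordinates. Hence $E(P)\ll_{n,\varepsilon}p^\varepsilon|P|^2$ for all such boxes.

The proof uses compactness, and we give no explicit values of $\delta$.

### 1.3. Method

Fouvry, Shparlinski and Xi [FSX, §6] estimate quadrilinear sums by applying Cauchy–Schwarz and then shifting several variables at once, in independent directions but with one common multiplier. The two arguments of $\chi$ then acquire different denominators, and Weil's bound reduces the problem to counting coincidences of ratios. Proposition 7 is an abstract form of this device. The freedom to use different denominators is what lets Theorem 2 pass the exponent $1/3$.

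Theorem 3 supplies the count. We take an extremal counterexample and grow it in small steps into an $\mathbb F_p$-subspace, using submodularity to keep its energy large. This is in the spirit of Hamidoune's isoperimetric method [Ha] and of Petridis [Pe]. The estimates at the two ends of the process correspond to Konyagin's use of a lattice and its dual. Subfields are detected by a tangent space computation, modelled on the proof of Martens' theorem on special divisors, together with the linear Kneser theorem. We keep track of sizes using coarse dimension, as in [Hr].

We use the Plünnecke–Ruzsa inequalities and Ruzsa's covering lemma freely [TV1], along with two elementary facts. First, by orthogonality of multiplicative characters and Hölder's inequality,
$$\#\{x_1x_2=x_3x_4\ne0:\ x_j\in X_j\}\le\prod_{j=1}^4E(X_j)^{1/4}.\tag{1}$$
Second, for nonempty $X,Y$,
$$M(Y)\le\big(|X+Y|/|X|\big)^2M(X).\tag{2}$$
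Indeed, if $Y$ has $N$ points in some coset of $bF$ and $X$ has at most $N'$ in each, then $|X+Y|\ge N|X|/N'$.

## 2. Two algebraic lemmas

Subspaces and dimensions are over $\mathbb F_p$. For subspaces $T,R\subseteq\mathbb F_q$, write $TR$ for the span of all products. If $F$ is a subfield, an *$F$-line* is a set $bF$ with $b\neq0$. Put $L_z(x,y)=x-zy$.

**Lemma 4.** *For a subspace $G\subseteq\mathbb F_q^2$ and $z\in\mathbb F_q^*$, put*
$$R_z(G)=\{x:(x,x/z)\in G\},\qquad T_z(G)=\{u\in\mathbb F_q:\ uR_z(G)\subseteq L_z(G)\}.$$
*For each integer $\tau\ge0$, there are $O_n(p^\tau)$ elements $z$ with $\dim T_z(G)\le\tau$.*

*Proof.* We may assume $\tau<n$, and count only those $z$ for which $L_z|_G$ has a given rank $m$. The matrix of $L_z|_G$ has entries of degree at most 1 in the $n$ coordinates of $z$. Its minors of order $m+1$ are $O_n(1)$ polynomials of degree at most $n$, and they vanish at the points being counted.

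At such a point, all these minors have zero derivative in the direction $u$ exactly when $(x,y)\mapsto-uy$ maps the kernel of $L_z|_G$ into its image. To see this, choose bases in which $L_z|_G$ is $\operatorname{diag}(I_m,0)$; a change of bases preserves the span of the minors. The condition says that $u\in zT_z(G)$.

So if $\dim T_z(G)\le\tau$, some $n-\tau$ minors have nonzero Jacobian at $z$ with respect to some $n-\tau$ coordinates. There are $O_n(p^\tau)$ ways to choose these minors, these coordinates, and the values of the other $\tau$ coordinates. For each choice, Bézout's theorem allows at most $n^n$ nonsingular solutions. ∎

We use the linear Kneser theorem of Hou, Leung and Xiang [HLX]: *if $T,R$ are nonzero subspaces of $\mathbb F_q$ and $F$ is the subfield $\{c:cTR\subseteq TR\}$, then*
$$\dim TR\ge\dim T+\dim R-\dim F.$$

Fix a basis $\gamma_1=1,\gamma_2,\dots,\gamma_f$ of each subfield $F$. For a subspace $W$, let $\mathcal V(W)$ be the collection of the subspaces
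$$V_{F,j}=W\cap\gamma_{j+1}^{-1}(\gamma_1W+\dots+\gamma_jW),\qquad1\le j<\dim F.$$
It has at most $n^2$ members.

**Lemma 5.** *Let $W\subseteq\mathbb F_q$ be a subspace and $z\ne0$. Put $R=W\cap zW$, $\Pi=W+zW$ and $k=\dim W-\dim R$. Assume that*

- *(a) $R$ is nonzero and lies in no $F$-line with $F$ a proper subfield;*
- *(b) every $V\in\mathcal V(W)$ with $V\cap zV\ne0$ satisfies $\dim V-\dim(V\cap zV)\ge k$.*

*Let $T$ be a subspace with $TR\subseteq\Pi$ and $\dim T>2k$. Then $TR=\Pi$, and some subfield $F$ satisfies*
$$\dim T+2\dim FW-2\dim\Pi\le\dim F.\tag{3}$$

*Proof.* Let $F=\{c:cTR\subseteq TR\}$ and $f=\dim F$. If $F=\mathbb F_q$, then $TR=\Pi=FW=\mathbb F_q$ and both claims hold. So let $F$ be proper. Kneser's theorem for $T$ and $FR$ gives
$$\dim T+\dim FR-f\le\dim TR\le\dim\Pi=\dim R+2k.\tag{4}$$
Hence $\dim FR<\dim R+f$. By (a), $\dim FR\ge2f$. It follows that $\dim R>f$ and $\dim FR<2\dim R$. Therefore $R\cap\gamma R\ne0$ for every $\gamma\in F^*$.

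Put $W_j=\sum_{l\le j}\gamma_lW$ and $R_j=\sum_{l\le j}\gamma_lR$, so that $R_j\subseteq W_j\cap zW_j$. For $j<f$ let $V=V_{F,j}$ and $R'=R\cap\gamma_{j+1}^{-1}R_j$. Then $0\ne R'\subseteq V\cap zV$, so (b) gives
$$(\dim W_{j+1}-\dim R_{j+1})-(\dim W_j-\dim R_j)=k-(\dim V-\dim R')\le0.$$
Thus $\dim FW-\dim FR\le k$. Since $FR\subseteq FW\cap zFW$, this and (4) yield
$$\dim TR\le\dim\Pi\le2\dim FW-\dim FR\le\dim FR+2k<\dim TR+f.$$
Both $\dim TR$ and $2\dim FW-\dim FR$ are multiples of $f$, so they are equal. Hence $TR=\Pi$ and $\dim FR=2\dim FW-\dim\Pi$. Substituting in (4) gives (3). ∎

## 3. Proof of Theorem 3

### 3.1. An extremal counterexample

A *$K$-approximate group* is a set $X=-X\ni0$ such that $X+X$ is covered by at most $K$ translates of $X$. Put
$$X\wedge Y=(X-X)\cap(Y-Y).$$

Let $X,Y$ be $K$-approximate groups. Then $X+Y$ is a $K^2$-approximate group. Also $X\wedge Y$ is a $K^6$-approximate group: its sumset is covered by $K^6$ sets $(x+X)\cap(y+Y)$, each of which lies in a translate of $X\wedge Y$. Moreover
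$$|X||Y|\le|X+Y|\,|X\wedge Y|\le K^4|X||Y|.\tag{5}$$
The first inequality holds because each sum has at most $|X\wedge Y|$ representations. For the second, fix a representation $x+y$ of each sum. The pairs $(x+e,y-e)$ with $e\in X\wedge Y$ are then distinct elements of $(X+X+X)\times(Y+Y+Y)$.

If $|A+A|\le K|A|$, then $D=A-A$ is a $K^5$-approximate group with $|D|\le K^2|A|$. By (2), $M(D)\le K^6M(A)$. Also $|A^*\cap zA^*|\le1+|D^*\cap zD^*|$, which gives $E(A)\le|A|^2+2E(D)$. So it suffices to treat approximate groups.

Let $n$ be the least degree for which the theorem fails. Then there are $\mu\ge0$, primes $p_i\to\infty$ and $p_i^{o(1)}$-approximate groups $A_i\subseteq\mathbb F_{p_i^n}$ with
$$M(A_i)\le p_i^{\mu+o(1)},\qquad\limsup_i\ \log_{p_i}\frac{E(A_i)}{|A_i|^2}>\mu.$$
Keep $\mu$ fixed, and let $\phi$ be the supremum of this upper limit over all such sequences. Thus $\mu<\phi\le n$. By diagonalisation we may choose the sequence so that $E(A_i)=p_i^{\phi+o(1)}|A_i|^2$. We shall derive the contradiction $\phi\le\mu$.

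By dyadic decomposition there are sets $Z_i$ of nonzero elements and numbers $N_i\ge1$ such that
$$|A_i^*\cap zA_i^*|\ge N_i\quad(z\in Z_i),\qquad|Z_i|N_i^2=p_i^{\phi+o(1)}|A_i|^2.\tag{6}$$
Since $|Z_i|N_i\le|A_i|^2$, we have $N_i\ge p_i^{\phi-o(1)}$. Pass to a subsequence on which $|Z_i|=p_i^{t+o(1)}$ for some $t$.

### 3.2. Limits

Let $\Omega=\{(i,z):z\in Z_i\}$. For $S\subseteq\Omega$ write $S_i=\{z:(i,z)\in S\}$. Call $S$ *negligible* if, for some $c>0$, we have $|S_i|\le p_i^{t-c}$ for all large $i$. Finite unions of negligible sets are negligible, and $\Omega$ is not negligible. So we may fix an ultrafilter $\omega$ on $\Omega$ containing no negligible set.

From now on all objects are families indexed by $(i,z)\in\Omega$, and we suppress the index. Statements about them are required to hold *almost everywhere*, that is, on a member of $\omega$. In particular, a bounded integer-valued family is constant. A family is **fixed** if it depends only on $i$. For a numerical family $g$ and a family of sets $X$, put
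$$\lg g=\lim_\omega\log_pg,\qquad\dim X=\lg|X|.$$
For subspaces this is the usual dimension.

If $S\in\omega$ and $g\ge0$, then
$$t+\lg g\le\lg\sum_{z'\in S_i}g(i,z')\tag{7}$$
whenever both limits are finite. Indeed, for any $c>0$, the points of $S$ at which both logarithms are within $c$ of their limits form a non-negligible set. This set has a fibre with more than $p_i^{t-c}$ elements.

For the rest of this section, *approximate group* means a family of $K$-approximate groups with $\lg K=0$. This class is closed under dilation, $+$ and $\wedge$. By (5),
$$\dim(X+Y)+\dim(X\wedge Y)=\dim X+\dim Y.\tag{8}$$
Define
$$\rho(X)=\dim(X\wedge zX),$$
$$\Phi(X)=t+2\rho(X)-2\dim X=t+2\dim X-2\dim(X+zX).$$
Both are invariant under nonzero dilations.

**Lemma 6.** *Let $X,Y,V$ be approximate groups.*

1. *Suppose $X\subseteq Y$ and $\dim Y-\dim X\le\eta$. On passing from $X$ to $Y$, each of $\rho(X)$ and $\dim(X+zX)$ increases by an amount in $[0,2\eta]$. Each of $\dim(V\wedge X)$ and $\dim(V+X)$ increases by an amount in $[0,\eta]$.*
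2. *$\Phi(X+Y)+\Phi(X\wedge Y)\ge\Phi(X)+\Phi(Y)$.*
3. *If $X$ is fixed and $\rho(X)>0$, then $\Phi(X)\le\rho(X)$.*
4. *If $X$ is fixed, $\rho(X)>0$ and $\lg M(X)\le\mu$, then $\Phi(X)\le\phi$.*

*Proof.* (1) All four quantities are monotone in $X$. By (8), the first two sum to $2\dim X$ and the last two sum to $\dim V+\dim X$.

(2) Put $X'=X+zX$ and $Y'=Y+zY$. Then
$$(X+Y)+z(X+Y)=X'+Y',\qquad(X\wedge Y)+z(X\wedge Y)\subseteq X'\wedge Y'.$$
Apply (8) to $X,Y$ and to $X',Y'$.

(3) Put $D=X-X$ and $g=|D^*\cap zD^*|$. Then $\dim D=\dim X$, and $\lg g=\rho(X)$ because $\rho(X)>0$. Since $\sum_zg\le|D|^2$, (7) gives $t+\rho(X)\le2\dim X$.

(4) Applying (7) to $g^2$ gives $\Phi(X)\le\lg(E(D)/|D|^2)$. By (2), $\lg M(D)\le\mu$. The $\omega$-limits of finitely many fixed quantities are realised along an ordinary subsequence $i\to\infty$. So the definition of $\phi$ gives $\lg(E(D)/|D|^2)\le\phi$. ∎

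By (6) and Lemma 6(4), the fixed approximate group $A=(A_i)$ satisfies
$$\Phi(A)=\phi,\qquad\rho(A)\ge\phi,\qquad\lg M(A)\le\mu.\tag{9}$$
Among all fixed approximate groups $A$ satisfying (9), and all fixed subspaces $W\supseteq A$, choose a pair with $w=\dim W$ minimal.

By (2) and Lemma 6(1), the set $A-A$ has the same $\dim$ and $\rho$ as $A$, and $\lg M(A-A)\le\mu$. So every subset of a dilate of $A-A$ satisfies the hypothesis on $M$ in Lemma 6(4).

### 3.3. Growing $A$ into $W$

**Step 1.** *There are an integer $N$ and fixed $b_1,\dots,b_N\in\mathbb F_p^*$ with $\dim(b_1A+\dots+b_NA)=w$.*

For each $i$, choose a hyperplane $W'$ of $W$ maximising $|A\wedge W'|$. If $\dim(A\wedge W')=\dim A$, then $A\wedge W'$ satisfies (9) by Lemma 6(1), contrary to the minimality of $w$. So there is $\sigma>0$ such that
$$|(A-A)\cap\ker\xi|\le p^{-\sigma}|A|$$
for every nonzero linear functional $\xi$ on $W$.

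Put $h(\xi)=|\mathbb E_{a\in A}\exp(2\pi\sqrt{-1}\,\xi(a)/p)|^2$. For $\xi\ne0$,
$$\mathbb E_{b\in\mathbb F_p}h(b\xi)=\Pr_{a,a'\in A}\big(\xi(a)=\xi(a')\big)\le p^{-\sigma}.$$
Take $N\ge n/\sigma$. By averaging, there are $b_1,\dots,b_N$ with $\sum_\xi\prod_lh(b_l\xi)\le2$. Parseval and Cauchy–Schwarz give $|b_1A+\dots+b_NA|\ge|W|/2$. Any $b_l=0$ may be replaced by 1, since $0\in A$.

**Step 2.** *Put $\eta=\phi/3$. There is a finite chain $A=C_0\subseteq\dots\subseteq C_m\subseteq W$ such that*
$$C_{j+1}=C_j+c_jA,\qquad\dim C_{j+1}-\dim C_j\le\eta,\qquad\dim C_m=w,$$
*where the $c_j\in\mathbb F_p^*$ are fixed.*

Suppose $C=C_j$ has been constructed and $\dim C<w-\eta$. By Step 1 and Lemma 6(1),
$$w-\dim C\le\sum_{l=1}^N\big(\dim(C+b_lA)-\dim C\big).$$
So some term exceeds $\eta/N$. Let $c_j$ be the least $c\in\{1,\dots,p-1\}$ with $|C+cA|\ge p^{\eta/N}|C|$. Since $A\subseteq C$, we have
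$$C+c_jA\subseteq C+C+(c_j-1)A.$$
If $C$ is $K$-approximate, minimality of $c_j$ gives $|C+c_jA|\le Kp^{\eta/N}|C|$. Thus $\dim C_{j+1}=\dim C_j+\eta/N$.

After finitely many such steps, $\dim C_j\ge w-\eta$. Finish by adding $b_1A,\dots,b_NA$ in turn.

**Step 3.** *For every fixed subspace $V\subseteq W$, the sequence $\Phi(V+C_j)$ is nondecreasing and ends at $\Phi(W)$.*

Put $X=(V+C_j)\wedge c_jA$, a subset of $c_j(A-A)$. By (8) and Lemma 6(1),
$$\dim X=\dim A-\big(\dim(V+C_{j+1})-\dim(V+C_j)\big)\ge\dim A-\eta.$$
Hence $\rho(X)\ge\phi-2\eta>0$. Lemma 6(4) gives $\Phi(X)\le\phi=\Phi(c_jA)$. Now Lemma 6(2) gives $\Phi(V+C_{j+1})\ge\Phi(V+C_j)$. The last term equals $\Phi(W)$ by Lemma 6(1).

Define the integer $k$ by $\dim(W+zW)=w+k$. The case $V=0$ shows that
$$\phi\le\Phi(C_j)\le\Phi(W)=t-2k\qquad(0\le j\le m).\tag{10}$$

### 3.4. The hypotheses of Lemma 5

**Step 4.** *Hypothesis (b) holds almost everywhere.*

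The members of $\mathcal V(W)$ are finitely many fixed subspaces of $W$. For a subspace $V$ we have $\Phi(V)=t-2(\dim V-\dim(V\cap zV))$. So it suffices to prove $\Phi(V)\le\Phi(W)$ for every fixed subspace $V\subseteq W$ with $\rho(V)>0$.

By Lemma 6(1), $\rho(V\wedge C_m)=\rho(V)>0$. Let $j$ be least with $\rho(V\wedge C_j)>0$. If $j=0$, then $\Phi(V\wedge C_j)\le\phi$ by Lemma 6(4). If $j>0$, then parts (3) and (1) of Lemma 6 give
$$\Phi(V\wedge C_j)\le\rho(V\wedge C_j)\le2\eta<\phi.$$
In both cases $\Phi(V\wedge C_j)\le\Phi(C_j)$ by (10). Lemma 6(2) and Step 3 now give $\Phi(V)\le\Phi(V+C_j)\le\Phi(W)$.

**Step 5.** *Hypothesis (a) holds almost everywhere.*

We have $\rho(W)\ge\rho(A)>0$, so $W\cap zW\ne0$. Suppose that, on some $S\in\omega$, it lies in an $F$-line with $F$ a proper subfield. We may take the degree of $F$ to be constant.

Put $D=A-A\subseteq W$, and $D_\ell=D^*\cap\ell$ for each $F$-line $\ell$. For $z\in S_i$ we have $D^*\cap zD^*=D_\ell\cap zD_{\ell'}$ for some pair $\ell,\ell'$. So (1) gives
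$$\sum_{z\in S_i}|D^*\cap zD^*|^2\le\Big(\sum_\ell E(D_\ell)^{1/2}\Big)^2.$$

If $A$ is $K$-approximate, then each $D\cap\ell=A\wedge\ell$ is a dilate of a $K^6$-approximate group in $F$. Its parameter $M$, computed in $F$, is at most $M(D)$. Theorem 3 holds in $F$ by minimality of $n$. Hence, for every $c>0$, we have $E(D_\ell)\ll p^{\mu+c}|D_\ell|^2$ uniformly in $\ell$.

The sum above is therefore $O(p^{\mu+c}|D|^2)$. By (7), $t+2\rho(A)\le\mu+2\dim A$. This says $\phi\le\mu$, which is false.

### 3.5. Conclusion

Fix $S\in\omega$ on which (a) and (b) hold, $\dim W=w$ and $\dim(W+zW)=w+k$.

**Step 6.** *We have $\dim(A+zA)=w+k$.*

Let $\Xi_z$ be the set of nonzero linear functionals on $W\times W$ that vanish on the kernel of $L_z|_{W\times W}$. Suppose $z\in S_i$ and $\xi\in\Xi_z$, and put $G=\ker\xi$. Then $R_z(G)=W\cap zW$, while $L_z(G)$ is a hyperplane of $W+zW$. Lemma 5 therefore forces $\dim T_z(G)\le2k$. By Lemma 4,
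$$\#\{z\in S_i:\xi\in\Xi_z\}\ll_np^{2k}\qquad\text{for every }\xi\ne0.\tag{11}$$

Let $\nu$ be the uniform probability measure on $C_j\times C_j$. Its image under $L_z$ is supported on $C_j+zC_j$. Cauchy–Schwarz and Parseval on $W+zW$ give
$$\frac{|W+zW|}{|C_j+zC_j|}-1\le\sum_{\xi\in\Xi_z}|\widehat\nu(\xi)|^2.$$
By (11) and Parseval on $W\times W$, the sum of the right side over $z\in S_i$ is $O_n(p^{2k}|W|^2/|C_j|^2)$.

Put $v_j=w+k-\dim(C_j+zC_j)\ge0$. If $v_j>0$, then (7) gives
$$t+v_j\le2k+2w-2\dim C_j,$$
which is the same as $\Phi(C_j)\le v_j$. By (10), each $v_j$ is thus either zero or at least $\phi$. But Lemma 6(1) gives $v_m=0$ and $v_j-v_{j+1}\le2\eta<\phi$. Descending induction gives $v_0=0$.

**Step 7.** *The contradiction.*

Let $T=T_z(W\times W)$. By Lemma 4 and (7) with $g=1$, we have $\dim T\ge t$. By (10), $t>2k$. So Lemma 5 supplies a subfield $F$ satisfying (3). Together with Step 6, this gives
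$$\phi=t+2\dim A-2(w+k)\le\dim F+2\dim A-2\dim FW.$$
The space $FW$ contains $A$ and is a union of $|FW|/|F|$ cosets of an $F$-line. One of these cosets contains at least $|A||F|/|FW|$ points of $A$. Hence $M(A)\ge|F||A|^2/|FW|^2$, and so
$$\phi\le\lg M(A)\le\mu.$$
This contradiction proves Theorem 3. ∎

## 4. The simultaneous shift

Let $s\in\{1,2\}$, and let $\chi_1,\dots,\chi_s$ be nontrivial multiplicative characters. For a nonempty set $\mathcal A\subseteq\mathbb F_q$, weights $|\gamma_v|\le1$ and an integer $r\ge1$, we have the Davenport–Erdős bound
$$\sum_{y\in\mathbb F_q^s}\Big|\mathbb E_{v\in\mathcal A}\gamma_v\prod_{j=1}^s\chi_j(y_j+v)\Big|^{2r}\ll_rq^s|\mathcal A|^{-r}+q^{s/2}.\tag{12}$$
To prove it, expand the power, as in [FSX, §3.1]. There are $O_r(|\mathcal A|^r)$ tuples $(v_1,\dots,v_{2r})$ in which no entry occurs exactly once. For every other tuple, Weil's theorem bounds each of the $s$ complete sums by $2r\sqrt q$.

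**Proposition 7.** *Let $\mathcal B=\prod_{l=1}^d\{0,\dots,H_l-1\}$. Let $\varphi:\mathbb Z^d\to\mathbb F_q^s$ be a homomorphism and $\lambda$ a unitary character of $\mathbb Z^d$. Let $Y$ be a random vector in $\mathbb F_q^s$, and let $m,u$ be uniform on $\mathcal B$, all three independent. Put*
$$X=Y+\varphi(m),\qquad U=\varphi(u),$$
*and let $(X',U')$ be an independent copy of $(X,U)$. Suppose that*

- *(i) $\Pr(\text{some coordinate of $X$ or $U$ vanishes})\ll q^{-\varepsilon}$;*
- *(ii) $\Pr(X_jU_j'=X_j'U_j\ne0\text{ for all }j)\ll q^{-s/2-\varepsilon}$.*

*Then, for some $\delta=\delta(n,d,\varepsilon)>0$,*
$$I:=\mathbb E_Y\Big|\mathbb E_m\,\lambda(m)\prod_j\chi_j(X_j)\Big|\ll q^{-\delta}.$$

*Proof.* Put
$$\sigma=\min\Big\{\frac1{2n},\frac{\varepsilon}{8d+8}\Big\},\qquad V=\lceil q^\sigma\rceil\le p,\qquad\Lambda=V^{2d+2}\ll q^{\varepsilon/4}.$$
At least $V^{-2d}|\mathcal B|$ points $u\in\mathcal B$ satisfy $u_l\le H_l/V^2$ for all $l$. Divide the unit circle into $V^2$ equal arcs. This gives a set $\mathcal U$ of at least $|\mathcal B|/\Lambda$ such points, and a number $\zeta$ with $|\zeta|=1$, such that $\lambda(u)=\zeta+O(V^{-2})$ on $\mathcal U$.

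For $u\in\mathcal U$ and $1\le v\le V$, the shift $m\mapsto m+vu$ changes the inner average in $I$ by $O_d(1/V)$. Also $\lambda(vu)=\zeta^v+O(1/V)$. Averaging over $u$ and $v$ gives
$$I\le\mathbb E_X\,\mathbb E_{u\in\mathcal U}\Big|\mathbb E_{v\le V}\,\zeta^v\prod_j\chi_j(X_j+vU_j)\Big|+O_d(1/V).$$
Define
$$g(y)=\mathbb E_{v\le V}\,\zeta^v\prod_j\chi_j(y_j+v),\qquad\nu(y)=\Pr(X_j=y_jU_j\ne0\text{ for all }j\mid u\in\mathcal U).$$
Conditioning on $u\in\mathcal U$ multiplies probabilities by at most $\Lambda$. So (i) and (ii) give
$$I\ll\sum_y\nu(y)|g(y)|+\Lambda q^{-\varepsilon}+V^{-1},\qquad\sum_y\nu(y)^2\ll\Lambda^2q^{-s/2-\varepsilon}.$$
Take $r=\lceil1/\sigma\rceil$. Since $\sum\nu\le1$, Hölder's inequality and (12) give
$$\sum\nu|g|\le\Big(\sum\nu\Big)^{1-1/r}\Big(\sum\nu^2\Big)^{1/(2r)}\Big(\sum|g|^{2r}\Big)^{1/(2r)}\ll q^{-\varepsilon/(4r)}.\qquad∎$$

We shall verify (ii) with the following lemma.

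**Lemma 8.** *Let $P,Q$ be progressions of rank at most $d$. Let $X,X',U,U'$ be independent random variables. Suppose each of $X,X'$ lies in a translate of $P$ and has point probabilities $O(1/|P|)$, and likewise for $U,U'$ and $Q$. Then, for every $c>0$,*
$$\Pr(XU'=X'U\ne0)\ll_{n,d,c}q^c\,\frac{\sqrt{M(P)M(Q)}}{|P||Q|}.$$

*Proof.* A progression of rank $d$ has doubling at most $2^d$, and $M$ is invariant under translation. By (1) and Theorem 3, the equation has $O(q^c|P||Q|\sqrt{M(P)M(Q)})$ solutions in the given translates. Each has probability $O(|P|^{-2}|Q|^{-2})$. ∎

## 5. Proof of Theorem 1

We need the following known consequence of Weil's theorem. *If $F(\theta)$ has degree $e$ over the finite field $F$, and $\chi$ is nontrivial on $F(\theta)^*$, then every additive character $\psi'$ of $F$ satisfies*
$$\Big|\sum_{y\in F}\chi(\theta+y)\psi'(y)\Big|\le e|F|^{1/2}.\tag{13}$$
See Katz [Ka] for trivial $\psi'$, and [PS, FW] for the mixed sum.

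Properness gives $|P|\le p^d$, so $n\le4d$. All constants below therefore depend only on $d$ and $\varepsilon$.

**Case 1: $M(P)\le q^\varepsilon$.** Apply Proposition 7 with $s=1$, $Y=g_0$, $\varphi(m)=\sum m_lg_l$ and $\lambda=\psi\circ\varphi$. The probability in (i) is at most $2/|P|$. By Lemma 8, the probability in (ii) is
$$\ll q^{\varepsilon/2}M(P)|P|^{-2}\le q^{-1/2-\varepsilon/2}.$$
So the character sum is $O(q^{-\delta}|P|)$.

**Case 2: $M(P)>q^\varepsilon$.** Then $|P\cap(a+bF)|>q^{\varepsilon/2}|F|^{1/2}$ for some subfield $F$, some $a$ and some $b\neq 0$.

Put $\sigma=\varepsilon/(4d)$. Split the range of each $m_l$ into $O(q^\sigma)$ intervals of diameter at most $q^{-\sigma}H_l$. One of the resulting cells of $P$ contains $\gg q^{\varepsilon/4}|F|^{1/2}$ points of $a+bF$. Subtracting one of these points from all of them gives a set $b\mathcal Y$ with $\mathcal Y\subseteq F$ and $|\mathcal Y|\gg q^{\varepsilon/4}|F|^{1/2}$.

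Every element of $b\mathcal Y$ has the form $\sum m_lg_l$ with $|m_l|\le q^{-\sigma}H_l$. Hence, with $f_x(y)=\chi(x+by)\psi(x+by)$,
$$\sum_{x\in P}\chi(x)\psi(x)=\sum_{x\in P}\mathbb E_{y,y'\in\mathcal Y}f_x(y+y')+O(q^{-\sigma}|P|).$$

Suppose $\chi$ is nontrivial on $F(x/b)^*$. By (13), every unnormalised Fourier coefficient of $f_x$ on $F$ has modulus at most $n|F|^{1/2}$. By Parseval, the inner average then has modulus at most $n|F|^{1/2}/|\mathcal Y|\ll q^{-\varepsilon/4}$.

Every remaining $x$ lies in $bF'$ for some proper subfield $F'$ with $\chi$ trivial on $F'^*$. Bound its contribution by 1. Subfields with $[\mathbb F_q:F']\ge4$ contribute at most $nq^{1/4}\le nq^{-\varepsilon}|P|$ in total. The others give the last term in the theorem. ∎

## 6. Proof of Theorem 2

Constants may depend on $n,K,\varepsilon$. Let $\Sigma$ denote the sum, and extend $\alpha,\beta$ by zero.

If $|B|\ge q^{1/2+\varepsilon/10}$, use Karatsuba's argument. Hölder's inequality and (12), with $s=1$ and $r=\lceil1/\varepsilon\rceil$, give
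$$\Sigma\ll|A||B|\big(q^{1/2}/|B|\big)^{1/(2r)},$$
which suffices. By symmetry we may now assume $|A|,|B|\le q^{1/2+\varepsilon/10}$. The hypothesis on proper subfields passes from $A+B$ to $A$ and $B$. Hence
$$M(A),M(B)\ll q^{\varepsilon/5},\qquad M(A+B)\ll|A|^2|B|^2/q.\tag{14}$$

**Passing to progressions.** Let $D=(A-A)\wedge(B-B)$, an $O(1)$-approximate group. Each element of $A+B$ has at most $|D|$ representations, so
$$|D||A+B|\ge|A||B|.\tag{15}$$
By Plünnecke–Ruzsa, $A+D$ and $B+D$ have bounded doubling, and sizes $O(|A|)$ and $O(|B|)$ respectively.

By the Green–Ruzsa theorem [GR], a set of bounded doubling lies in a proper coset progression of bounded rank and comparable size; for properness see [TV2, Corollary 1.18]. A subgroup of $\mathbb F_q$ is a proper progression of rank at most $n$. We therefore obtain proper progressions of bounded rank
$$P\supseteq A+D,\qquad Q\supseteq B+D,\qquad J\supseteq D+D,$$
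with $|P|\ll|A|$, $|Q|\ll|B|$ and $|J|\ll|D|$.

Ruzsa's inequality $|X||Y+Z|\le|X+Y||X+Z|$ gives $|P+Q|\ll|A+Q|\ll|A+B|$. So (2) yields
$$M(P),M(J)\ll M(A),\qquad M(Q)\ll M(B),\qquad M(P+Q)\ll M(A+B).\tag{16}$$

**Removing the weights.** For an additive character $\psi$, define
$$\alpha_\psi(x)=\sum_{e\in D}\alpha(x+e)\overline{\psi(e)},\qquad\beta_\psi(y)=\sum_{e\in D}\beta(y+e)\overline{\psi(e)},$$
$$f_\psi(x)=\mathbb E_{e\in J}\,\chi(x+e)\psi(e).$$
Then $\alpha_\psi$ is supported on $P$ and $\beta_\psi$ on $Q$. Averaging over all $\psi$ and using $D+D\subseteq J$, we get
$$\frac{|D|^2}{|J|}\Sigma=\mathbb E_\psi\sum_{x\in P}\sum_{y\in Q}\alpha_\psi(x)\beta_\psi(y)f_\psi(x+y).$$
Two applications of Cauchy–Schwarz, together with $|f_\psi|\le1$, bound the double sum by
$$\|\alpha_\psi\|_2\|\beta_\psi\|_2\,(|P||Q|)^{1/2}I_\psi^{1/4},$$
where
$$I_\psi=\mathbb E_{x_1,x_2\in P}\Big|\mathbb E_{y\in Q}\,\mathbb E_{e_1,e_2\in J}\,\chi(x_1+y+e_1)\,\overline\chi(x_2+y+e_2)\,\psi(e_1-e_2)\Big|.$$
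By Parseval, $\mathbb E_\psi\|\alpha_\psi\|_2^2\le|D||A|$, and likewise for $\beta$. Therefore
$$\Sigma\ll|A||B|\max_\psi I_\psi^{1/4}.\tag{17}$$

**Shifting $y,e_1,e_2$ simultaneously.** Apply Proposition 7 with $s=2$, taking $\mathcal B$ to be the product of the boxes parametrising $Q,J,J$. The base points are absorbed into $Y$. Then
$$X=(x_1+y+e_1,\ x_2+y+e_2),\qquad U=(\tilde y+\tilde e_1,\ \tilde y+\tilde e_2)+\text{constant},$$
where all the variables are independent and uniform on their progressions. The probability in (i) is at most $4/|Q|\le4q^{-\varepsilon}$.

For (ii), first note that $x_1+y$ has point probabilities $O(1/|P+Q|)$. Indeed, suppose some element of $P+Q$ has $N$ representations. Adding these to one fixed representation of each element of $P+Q$ gives distinct pairs, so
$$N|P+Q|\le|P+P||Q+Q|\ll|P||Q|.$$

Condition on $e_1,\tilde e_1$ and their primed copies. Lemma 8 for $P+Q$ and $Q$ then bounds the probability of the equation with $j=1$.

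That equation does not involve $x_2,\tilde e_2$ or their primed copies. Condition on all the other variables. Lemma 8 for $P$ and $J$ then bounds the conditional probability of the equation with $j=2$.

Multiplying the two bounds and using (14)–(16), the probability in (ii) is
$$\begin{aligned}
&\ll q^{\varepsilon/5}\,\frac{\sqrt{M(P+Q)M(Q)M(P)M(J)}}{|P+Q||Q||P||J|}\\
&\ll q^{\varepsilon/2}\,\frac{|A||B|q^{-1/2}}{|A|^2|B|^2}\le q^{-1-\varepsilon/2}.
\end{aligned}$$
Proposition 7 gives a power saving for $I_\psi$, uniformly in $\psi$. The theorem follows from (17). ∎
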